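\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\En}{\mathcal E}

\title{The growth rate of the chromatic number of spheres,\\ and the bound $\chi(\R^n)\ge(1+\sqrt2-o(1))^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\chi(S_r^{n-1})$ be the least number of colours needed for a sphere of radius $r$ in $\R^n$ if points at distance $1$ must receive different colours. We prove that $\chi(S_r^{n-1})=(2r+o(1))^n$ for $1/2<r\le\sqrt3/2$. This is the full range of radii in which the formula holds. Our bound for larger radii gives $\chi(\R^n)\ge(1+\sqrt2-o(1))^n$. The best previous lower base was $2$, and the best upper base is $2.598\ldots$. Colourings are not assumed to be measurable.
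\end{abstract}

\section{Introduction}

For $X\subset\R^n$, let $\chi(X)$ be the chromatic number of the graph on $X$ that joins points at Euclidean distance $1$.

\subsection*{Previous results}

\emph{Spheres.} Erd\H os conjectured that $\chi(S_r^{n-1})\to\infty$ for each $r>1/2$, and Lov\'asz \cite{Lov} proved that $\chi(S_r^{n-1})\ge n$. Raigorodskii \cite{Rai10} showed that the growth is exponential. For $r<1/\sqrt2$ his base is $2q^q(1-q)^{1-q}$ with $q=1/(8r^2)$, which is less than $1.14$. Later lower bounds, also obtained by the linear algebra method, are due to Kostina \cite{Kos} and to Akhiiarov, Koshelev, Kupavskii and Raigorodskii \cite{AKKR}.

In the other direction, Rogers' covering theorem \cite{Rog} gives
\begin{equation}\label{rogers}
\chi(S_r^{n-1})\le Cn^{5/2}(2r)^n\qquad(r>1/2,\ n\ge9)
\end{equation}
with an absolute constant $C$; see \cite[Section 6]{Rai10}. Prosanov \cite{Pro} improved the base for $r>\sqrt5/2$. Bikeev, Voronov and Raigorodskii \cite{BVR} recently proved
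\begin{equation}\label{bvr}
\chi(S_r^{n-1})\le\Big(\frac{3\sqrt3}{2}\Big(1-\frac1{4r^2}\Big)+o(1)\Big)^n\qquad(r>\sqrt3/2),
\end{equation}
and this base is strictly less than $2r$. As far as we know, the exponential growth rate had not been determined for any $r>1/2$.

\emph{Euclidean space.} Frankl and Wilson \cite{FW} proved $\chi(\R^n)\ge(1.207\ldots+o(1))^n$, and Raigorodskii \cite{Rai00} raised the base to $1.239\ldots$. Larman and Rogers \cite{LR} proved an upper bound with base $3$. The current bounds are
\[
(2+o(1))^n\le\chi(\R^n)\le(3\sqrt3/2+o(1))^n,
\]
both proved by Davies in \cite{Dav}. (See also \cite{Dav2}, where the upper base is credited to Hoffman.) Davies conjectured that one of these two bases is the true one.

\subsection*{New results}

Put
\[
b(r)=\begin{cases}2r,&1/2<r\le\sqrt3/2,\\[3pt]
\sqrt{1-\frac1{2r^2}}+\sqrt{2-\frac1{2r^2}},&r\ge\sqrt3/2.\end{cases}
\]

\begin{theorem}\label{thm:sphere}
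For every fixed $r>1/2$ we have $\chi(S_r^{n-1})\ge(b(r)-o(1))^n$. Hence, by \eqref{rogers} and \eqref{bvr},
\[
\lim_{n\to\infty}\chi(S_r^{n-1})^{1/n}=2r\quad\text{if and only if}\quad r\le\sqrt3/2 .
\]
\end{theorem}

\begin{theorem}\label{thm:space}
We have $\chi(\R^n)\ge\chi(\mathbb Q^n)\ge(1+\sqrt2-o(1))^n$. Moreover, a measurable subset of $\R^n$ with no two points at distance $1$ has upper density at most $(1+\sqrt2-o(1))^{-n}$.
\end{theorem}

Theorem \ref{thm:space} excludes one of the two alternatives in Davies' conjecture. We do not determine the rate when $r>\sqrt3/2$. For $r=1$ the lower and upper bases are now $1.931\ldots$ and $1.948\ldots$, and for $\R^n$ they are $2.414\ldots$ and $2.598\ldots$.

For small spheres we also have a bound that is uniform in the radius.

\begin{theorem}\label{thm:uniform}
There are absolute constants $c,C>0$ such that, for all $n\ge12$ and $1/2<r\le1/\sqrt2$,
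\[
cn^{-3/2}(2r)^n\le\chi(S_r^{n-1})\le Cn^{5/2}(2r)^n .
\]
In particular, $\chi(S_{r_n}^{n-1})$ is bounded by a polynomial in $n$ if and only if $r_n\le\frac12+O(\frac{\ln n}{n})$. It exceeds $n+1$ for large $n$ if $r_n\ge\frac12+\frac{2\ln n}{n}$.
\end{theorem}

In \cite{Rai10} the last conclusion required $r_n\ge\frac12+Cn^{-0.475}$. For exact values on very small spheres, see \cite{Small}.

\subsection*{The two ingredients}

Let $\sigma$ be the uniform probability measure on the unit sphere $S^{n-1}$ and let $d$ be angular distance. Write $A_\rho=\{z:d(z,A)\le\rho\}$. For $\theta\in(0,\pi)$, a set is \emph{$\theta$-avoiding} if no two of its points are at angle $\theta$. Let $m_n(\theta)$ be the supremum of $\sigma(A)$ over measurable $\theta$-avoiding sets $A\subset S^{n-1}$. By inner regularity, compact sets suffice. Throughout,
\[
\alpha=\theta/2,\qquad t=\cos\theta,\qquad t_+=\max(t,0),\qquad\beta=\arccos\sqrt{t_+}.
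\]
Unit distance on a sphere of radius $r$ corresponds to $\sin\alpha=1/(2r)$, that is, to $t=1-1/(2r^2)$.

The main ingredient says that, up to distance $\beta$, every $\theta$-avoiding set expands essentially as fast as a cap of diameter $\theta$.

\begin{theorem}\label{thm:expand}
Fix $\theta\in(0,\pi)$, $\rho\in(0,\beta)$ and $a>\alpha$ with $a+\rho<\pi/2$. For all sufficiently large odd $n$, every compact $\theta$-avoiding set $A\subset S^{n-1}$ satisfies
\[
\sigma(A_\rho)\ge\Big(\frac{\sin(a+\rho)}{\sin a}\Big)^n\sigma(A).
\]
\end{theorem}

The second ingredient removes measurability. It is a spherical counterpart of the density part of Davies' transference theorem for $\R^n$ \cite{Dav}. His proof works with Cayley graphs of groups of translations, which are not available on a sphere.

\begin{theorem}\label{thm:transfer}
Fix $n\ge11$ and $\theta\in(0,\pi)$. Let $N_j,D_j$ be positive integers with
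\[
N_j\equiv1,\quad D_j\equiv0\pmod{j!},\qquad D_j/N_j\to2-2t .
\]
Let $V_j=\{x\in\Z^n:|x|^2=N_j\}$. If $A_j\subset V_j$ contains no pair with $|x-y|^2=D_j$, then $\limsup_j|A_j|/|V_j|\le m_n(\theta)$.
\end{theorem}

The constant $1+\sqrt2$ is easy to explain in a special case, by an argument in the style of Blichfeldt and Rankin. Suppose that $A\subset\R^n$ consists of pieces of diameter less than $1$ at mutual distances greater than $1$. A ball of radius $1/\sqrt2$ meets at most $n+1$ pieces. By the Brunn--Minkowski and isodiametric inequalities, the $1/\sqrt2$-neighbourhood of a piece has at least $(1+\sqrt2)^n$ times its volume. So $A$ has density at most $(n+1)(1+\sqrt2)^{-n}$.

A general avoiding set has no such pieces, and we use a diffusion instead. If $A$ expands too slowly, we run a diffusion in a neighbourhood of $A$ and map it back to $A$. A heat kernel bound shows that the resulting process eventually moves farther than the forbidden distance. A convexity argument shows that, with probability bounded away from zero, it does not jump over that distance. The process must therefore produce many pairs at nearly the forbidden distance. Lemma \ref{lem:pairs} below shows that there are too few such pairs.

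\section{Pairs in an avoiding set}

Let $n\ge3$. The inner product of two independent uniform points of $S^{n-1}$ has density $c_n(1-s^2)^{(n-3)/2}$, where $1/2\le c_n\le\sqrt n$. A cap of angular radius $\varphi$ has measure $v(\varphi)=c_n\int_0^\varphi\sin^{n-2}x\,dx$. Comparison with $\int_0^\varphi\sin^{n-2}x\cos x\,dx$ gives
\begin{equation}\label{cap}
v(\varphi)\ge\frac{\sin^n\varphi}{2n},\qquad v'(\varphi)\ge(n-1)\cot\varphi\cdot v(\varphi)\qquad(0<\varphi<\pi/2).
\end{equation}

We use the standard harmonic expansion, as in \cite{BNOV,DP}. Let $G_\ell$ be the Gegenbauer polynomials for $S^{n-1}$, normalized by $G_\ell(1)=1$. Then $|G_\ell|\le1$ on $[-1,1]$, and $G_\ell(s)\to0$ as $\ell\to\infty$ if $|s|<1$. For a real $h\in L^2(\sigma)$ with harmonic components $h_\ell$, and unit vectors $x,y$ with $x\cdot y=s$, the Funk--Hecke formula gives
\begin{equation}\label{FH}
R_h(s):=\int_{SO(n)}h(Ox)h(Oy)\,dO=\sum_{\ell\ge0}\|h_\ell\|_2^2\,G_\ell(s).
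\end{equation}
The image of $h(x)h(y)\,d\sigma(x)d\sigma(y)$ under the inner product has the continuous density $c_n(1-s^2)^{(n-3)/2}R_h(s)$.

For a set $A$ of positive measure, define a measure on $[-1,1]$ by
\[
\Gamma_A(I)=\frac{(\sigma\times\sigma)\{(x,y)\in A^2:x\cdot y\in I\}}{\sigma(A)} .
\]

\begin{lemma}\label{lem:pairs}
Let $n\ge5$ be odd, and let $A\subset S^{n-1}$ be compact and $\theta$-avoiding, with $\sigma(A)>0$. Then, for every $\eta>0$,
\[
\Gamma_A([t-\eta,t+\eta])\le\sqrt n\,(2\eta)^{(n-1)/2},\qquad
\Gamma_A((t,1])\le4\sqrt n\,\sin^{n-1}\alpha .
\]
\end{lemma}

\begin{proof}
Write $n=2k+3$. By \eqref{FH}, $\Gamma_A$ has density $c_ng$, where
\[
g(s)=\sum_\ell a_\ell(1-s^2)^kG_\ell(s),\qquad a_\ell\ge0,\quad\sum_\ell a_\ell=1 .
\]
Rodrigues' formula reads
\[
(1-s^2)^kG_\ell(s)=\frac{(-1)^\ell k!}{2^\ell(k+\ell)!}\,\frac{d^\ell}{ds^\ell}(1-s^2)^{k+\ell}.
\]
So the $k$th derivative of this function is $(-2)^kk!$ times the Legendre polynomial of degree $k+\ell$, which is bounded by $1$ in absolute value on $[-1,1]$. Its derivatives of order less than $k$ vanish at $1$. We may therefore differentiate the series $k$ times, and we obtain $g\in C^k[-1,1]$ with
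\[
|g^{(k)}|\le2^kk!,\qquad g^{(i)}(1)=0\quad(0\le i<k).
\]

Since $A$ is compact, it avoids all inner products in a neighbourhood of $t$, and $g$ vanishes there. Taylor's theorem gives $g(s)\le(2|s-t|)^k$, which proves the first bound.

Let $U$ be the monic Chebyshev polynomial of degree $k$ for $[t,1]$, so that $|U|\le2((1-t)/4)^k$ on this interval. Integrating by parts $k$ times, with no boundary terms, we get
\[
\int_t^1g=\frac{(-1)^k}{k!}\int_t^1g^{(k)}U\le4\Big(\frac{1-t}2\Big)^{k+1}=4\sin^{n-1}\alpha.\qedhere
\]
\end{proof}

\section{Proof of the expansion theorem}

Suppose that Theorem \ref{thm:expand} fails for an infinite sequence of odd $n$. Limits are taken along this sequence, and $n$ is assumed large. Fix $\rho'\in(\rho,\beta)$. Fix $\varepsilon>0$ such that $\rho/\varepsilon$ is an integer and
\begin{equation}\label{eps}
2\varepsilon<a-\alpha,\qquad e^{6\varepsilon\cot\alpha}\sin\alpha<\sin a .
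\end{equation}
Put $\Lambda=e^{n\varepsilon\cot\alpha}$.

For each $n$ take a counterexample $A$. Triangulate the sphere into closed cells of diameter less than $\rho'-\rho$, and replace $A$ by the union of the cells that meet it. If the triangulation is fine enough, then by compactness the new set is still $\theta$-avoiding and still a counterexample.

\subsection*{Step 1. A subset of least expansion}

We choose a subset by minimizing an expansion ratio, as in Petridis' proof of Pl\"unnecke's inequality \cite{Pet}. Among all nonempty unions $C$ of cells of $A$ and all $\tau\in\{0,\varepsilon,2\varepsilon,\dots,\rho\}$, take a pair minimizing
\[
\frac{\sigma(C_\tau)}{\sigma(C)}\Big(\frac{\sin a}{\sin(a+\tau)}\Big)^n .
\]
The minimum is less than $1$, so $\tau\ge\varepsilon$. Put $\gamma=a+\tau$ and $J=\sigma(C_\tau)/\sigma(C)$. Note that $\alpha<\gamma-3\varepsilon<\gamma<\pi/2$. We have
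\begin{equation}\label{min}
J<\Big(\frac{\sin\gamma}{\sin a}\Big)^n,\qquad
\frac{\sigma(C_\tau)}{\sigma(C_{\tau-\varepsilon})}\le\Big(\frac{\sin\gamma}{\sin(\gamma-\varepsilon)}\Big)^n\le e^{n\varepsilon\cot(\gamma-\varepsilon)}\le\Lambda .
\end{equation}

Minimality also gives $\sigma(C'_\tau)\ge J\sigma(C')$ for every union $C'$ of cells of $C$. This is Hall's condition. Apply the max-flow min-cut theorem to the cells of $C$ and the atoms of the finite algebra generated by their $\tau$-neighbourhoods. Since $\sigma$ is nonatomic, we obtain a partition of $C_\tau$, up to a null set, into Borel sets $B(Y)\subset Y_\tau$ with $\sigma(B(Y))=J\sigma(Y)$, one for each cell $Y$ of $C$.

Map each $B(Y)$ measurably to $Y$ so that normalized measure goes to normalized measure. This defines, almost everywhere, a map $T:C_\tau\to C$ with
\begin{equation}\label{T}
d(z,Tz)\le\rho',\qquad T_*(\sigma|_{C_\tau})=J\,\sigma|_C .
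\end{equation}
No regularity of $T$ will be needed.

\subsection*{Step 2. A diffusion}

Let $D$ be the open set $\{z:d(z,C)<\tau\}$, and put
\[
\kappa=n\cot(\gamma-2\varepsilon),\qquad w(z)=\exp\big(-\kappa\,(d(z,C)-\tau+\varepsilon)_+\big).
\]
Then $|\nabla w|\le\kappa w$ almost everywhere, $w=1$ on $C_{\tau-\varepsilon}$, and $\Lambda^{-1}\le w\le1$ on $D$. Let $\mu$ be the probability measure on $D$ proportional to $w\sigma$. By \eqref{min} and \eqref{T},
\begin{equation}\label{mu}
\frac1{\Lambda\sigma(C_\tau)}\le\frac{d\mu}{d\sigma}\le\frac{\Lambda}{\sigma(C_\tau)}\ \text{ on }D,\qquad
T_*\mu\le\frac{\Lambda}{\sigma(C)}\,\sigma|_C .
\end{equation}
In the rest of this section, norms and inner products of functions refer to $\mu$.

Consider the Dirichlet form
\[
\En(f)=\frac1n\int|\nabla f|^2\,d\mu,\qquad f\in H_0^1(D),
\]
and let $(P_u)_{u\ge0}$ be its heat semigroup on $L^2(\mu)$. We use only standard properties. The operators $P_u$ are self-adjoint, preserve nonnegativity and contract every $L^p(\mu)$, and $\frac d{du}\|P_uf\|_2^2=-2\En(P_uf)$ for $u>0$. For $f\in H^1_0(D)$ the spectral theorem gives
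\begin{equation}\label{short}
\|P_uf-f\|_2^2\le u\,\En(f).
\end{equation}
For vector-valued functions, $P_u$ acts on each coordinate and $\En$ is summed over the coordinates.

The weight $w$ makes the boundary of $D$ negligible. Let
\[
\zeta(z)=\min\{1,\ n(\tau-d(z,C))_+\},
\]
which belongs to $H_0^1(D)$. Where $\zeta<1$ we have $w\le e^{-\kappa\varepsilon+\kappa/n}$. Since $\cot(\gamma-2\varepsilon)-\cot(\gamma-\varepsilon)\ge\varepsilon$, \eqref{min} gives $\mu(\zeta<1)\le e^{\cot\alpha-n\varepsilon^2}$. As $|\nabla\zeta|\le n$, it follows that
\begin{equation}\label{zeta}
\int\zeta\,d\mu\to1,\qquad\En(\zeta)\to0 .
\end{equation}

\subsection*{Step 3. A heat kernel bound}

We follow the classical route from isoperimetry to heat kernel bounds, due to Cheeger, Nash and Grigor'yan; see \cite{Gri}. Put
\[
p_0=\frac{v(\gamma-3\varepsilon)}{\Lambda\sigma(C_\tau)},\qquad c=\frac{\sin^2\varepsilon}{64}.
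\]
We claim that if $f\in H_0^1(D)$ and $\mu(f\ne0)\le p$, where $0<p\le p_0$, then
\begin{equation}\label{FK}
\En(f)\ge cn\,(p_0/p)^{2/n}\,\|f\|_2^2 .
\end{equation}

Extend $f$ by zero, and define $\varphi\le\gamma-3\varepsilon$ by $v(\varphi)=(p/p_0)v(\gamma-3\varepsilon)$. By \eqref{mu}, $\sigma(f\ne0)\le v(\varphi)$. Caps minimize perimeter among subsets of the sphere of given measure. So, by \eqref{cap}, a set of measure at most $v(\varphi)$ has perimeter at least $(n-1)\cot\varphi$ times its measure. The coarea formula now gives
\[
(n-1)\cot\varphi\int wf^2\,d\sigma\le\int|\nabla(wf^2)|\,d\sigma
\le\kappa\int wf^2\,d\sigma+2\int w|f||\nabla f|\,d\sigma .
\]
Furthermore,
\[
(n-1)\cot\varphi-\kappa=\frac{n\sin(\gamma-2\varepsilon-\varphi)}{\sin\varphi\,\sin(\gamma-2\varepsilon)}-\cot\varphi
\ge\frac{n\sin\varepsilon-1}{\sin\varphi}\ge\frac{n\sin\varepsilon}{2\sin\varphi}.
\]
By \eqref{cap}, $\sin\varphi\le2v(\varphi)^{1/n}\le2(p/p_0)^{1/n}$. The Cauchy--Schwarz inequality now yields \eqref{FK}.

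Next let $f\in L^2(\mu)$ be nonnegative with $\|f\|_1=1$. Put $I(u)=\|P_uf\|_2^2$ and $y(u)=p_0I(u)/4$. These functions are nonincreasing. The function $(P_uf-I/4)_+$ is nonzero on a set of $\mu$-measure at most $4/I$. Its squared norm is at least $I-2(I/4)\|P_uf\|_1\ge I/2$, and its energy is at most $\En(P_uf)$. As long as $y\ge1$, \eqref{FK} therefore gives $y'\le-cn\,y^{1+2/n}$, that is, $(y^{-2/n})'\ge2c$. Hence
\[
y(u)\le\max\{1,(2cu)^{-n/2}\}.
\]
Since $\|P_u\|_{1\to\infty}\le\|P_{u/2}\|_{1\to2}^2$, the operator $P_u$ has a kernel $k_u$ with respect to $\mu$, and
\begin{equation}\label{heat}
0\le k_u(z,z')\le\frac4{p_0}\max\{1,(cu)^{-n/2}\}.
\end{equation}

Let $\nu_u$ be the image of $k_u(z,z')\,d\mu(z)d\mu(z')$ under $(z,z')\mapsto Tz\cdot Tz'$. It is a measure on $[-1,1]$ of mass at most $1$. By \eqref{mu} and \eqref{heat},
\[
\nu_u\le\frac{4\Lambda^3J}{v(\gamma-3\varepsilon)}\max\{1,(cu)^{-n/2}\}\,\Gamma_C .
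\]
Using \eqref{cap}, \eqref{min} and $(\sin\gamma/\sin(\gamma-3\varepsilon))^n\le\Lambda^3$, we obtain
\[
\nu_u\le8n\Big(\frac{e^{6\varepsilon\cot\alpha}}{\sin a}\Big)^n\max\{1,(cu)^{-n/2}\}\,\Gamma_C .
\]
Apply Lemma \ref{lem:pairs} to $C$, and recall \eqref{eps}. This gives two conclusions.
\begin{itemize}
\item[(A)] For every fixed $u\ge1/c$ we have $\nu_u((t,1])\to0$.
\item[(B)] For every $u_0>0$ there is $\eta\in(0,1-t)$, independent of $n$, such that $\nu_u([t-\eta,t+\eta])\to0$ for every $u\ge u_0$.
\end{itemize}

\subsection*{Step 4. Short times}

Since $\rho'<\beta$, we can fix $u_0>0$ with $\cos\rho'-\sqrt{u_0}>\sqrt{t_+}$. Regard $T$ as an $\R^n$-valued function, and let $F(z)=\zeta(z)z$. Then $\|T\|_2=1$ and $\|F\|_2\le1$. On the sphere, $\sum_i|\nabla z_i|^2=n-1$ and $\sum_iz_i\nabla z_i=0$, so $\En(F)\le1+\En(\zeta)$. By \eqref{T}, \eqref{short} and \eqref{zeta},
\[
\|P_{u_0/2}T\|_2\ge\langle T,P_{u_0/2}F\rangle\ge\langle T,F\rangle-\sqrt{u_0\En(F)/2}\ge\cos\rho'-\sqrt{u_0}
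\]
for large $n$. On the other hand,
\[
\|P_{u_0/2}T\|_2^2=\langle T,P_{u_0}T\rangle=\int s\,d\nu_{u_0}(s)\le t_++\nu_{u_0}((t,1]).
\]
Define $\ell(u)=\liminf_n\nu_u((t,1])$. We have shown that $\ell(u_0)>0$.

\subsection*{Step 5. From short times to long times}

Take $\eta$ from (B), and fix $q\in(1,2]$ with $q(1-t-\eta)\le1-t$. We show that
\begin{equation}\label{step}
u\ge u_0\ \text{ and }\ \ell(u)>0\quad\Longrightarrow\quad\ell(qu)>0 .
\end{equation}

Let $\lambda>0$ be independent of $n$, and put $M(u)=\int e^{\lambda(s-1)}d\nu_u(s)$. Expanding the exponential gives $e^{\lambda(x\cdot y-1)}=\sum_i\phi_i(x)\phi_i(y)$, where the $\phi_i$ are real multiples of monomials and $\sum_i\phi_i^2=1$ on the sphere. By the spectral theorem,
\[
M(u)=\sum_i\langle\phi_i\circ T,\ P_u(\phi_i\circ T)\rangle=\int_{[0,\infty)}e^{-u\omega}\,d\varrho(\omega)
\]
for a probability measure $\varrho$. Jensen's inequality gives $M(qu)\ge M(u)^q$.

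By (B),
\[
\liminf_nM(u)\ge\ell(u)e^{-\lambda(1-t-\eta)},\qquad
M(qu)\le\nu_{qu}((t,1])+e^{-\lambda(1-t+\eta)}+o(1).
\]
Therefore
\[
\ell(qu)\ge e^{-\lambda(1-t)}\big(\ell(u)^2-e^{-\lambda\eta}\big).
\]
This is positive when $\lambda$ is large enough, which proves \eqref{step}.

By induction, $\ell(q^iu_0)>0$ for every $i\ge0$. This contradicts (A) as soon as $q^iu_0\ge1/c$. Theorem \ref{thm:expand} is proved.\qed

\section{Proof of the transference theorem}

We combine the circle method with an energy increment over residue classes, in the spirit of Magyar's work on distances in dense subsets of $\Z^n$ \cite{Mag}. In this section $n\ge11$ and $\theta$ are fixed, and implied constants depend only on them. Write $e(x)=e^{2\pi ix}$. Cubes are parallel to the axes. Note that the hypotheses force $N_j\to\infty$.

\subsection{Lattice points in residue classes}

We quote the classical asymptotic formula for sums of $n\ge5$ squares \cite{Mal}. For a fixed class $a\in(\Z/Q\Z)^n$ and a continuous function $F$ on $S^{n-1}$, as $N\to\infty$,
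\[
\sum_{\substack{|x|^2=N\\x\equiv a\ (Q)}}F\Big(\frac{x}{\sqrt N}\Big)
=\frac{\pi^{n/2}}{\Gamma(n/2)}N^{n/2-1}\Big(\mathfrak S_{Q,a}(N)\int F\,d\sigma+o(1)\Big).
\]
Here the singular series
\[
\mathfrak S_{Q,a}(N)=\lim_{k\to\infty}(k!)^{1-n}\,\#\{x\bmod k!:\ x\equiv a\ (Q),\ |x|^2\equiv N\ (k!)\}
\]
converges uniformly in $N$, and is the absolutely convergent product of the local densities. In particular $\mathfrak S_{Q,a}(N_j)\to\mathfrak S_{Q,a}(1)$.

From now on $4\mid Q$. Let $X_Q$ be the set of classes modulo $Q$ that contain a solution of $|x|^2=1$ in $\Z_p^n$ for every prime $p$. If $\tilde a$ is such a solution, then $\tilde a+Qz$ is another exactly when
\begin{equation}\label{hensel}
\tilde a\cdot z+(Q/2)|z|^2=0 .
\end{equation}
For $p\mid Q$, the left side reduces modulo $p$ to a nonzero linear form, so Hensel's lemma applies. It shows that $\mathfrak S_{Q,a}(1)$ has the same positive value for all $a\in X_Q$. For other classes it is zero.

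Put $V_{j,Q,a}=\{x\in V_j:x\equiv a\ (Q)\}$. We use the following three facts.

\begin{itemize}
\item[(F1)] For $x$ uniform in $V_j$, the pair $(x/\sqrt{N_j},\,x\bmod Q)$ converges in law to the product of $\sigma$ and the uniform measure on $X_Q$. For $a\in X_Q$, the ratio $|V_{j,Q,a}|/N_j^{n/2-1}$ has a positive limit.
\item[(F2)] Every class of $X_Q$ contains the same number of classes of $X_{Qq}$, and this number is at least $q^{n-2}$.
\item[(F3)] Let $2L\mid Q$ and $a\in X_Q$. If $a',a''$ are independent uniform classes of $X_{QL}$ inside $a$, then $(a'-a'')/Q$ is uniform on $a^\perp=\{v\in(\Z/L\Z)^n:a\cdot v=0\}$.
\end{itemize}

Fact (F1) follows from the discussion above. For (F2) it suffices to treat a prime $q=p$. If $p\mid Q$, then \eqref{hensel} gives exactly $p^{n-1}$ classes. If $p\nmid Q$, then $p$ is odd, and the classes correspond to the solutions of $|x|^2=1$ modulo $p$. There are at least $p^{n-2}$ of these, since every residue modulo $p$ is a sum of two squares. For (F3), equation \eqref{hensel} reduces modulo $L$ to $a\cdot z=0$, and every solution of this congruence lifts by Hensel's lemma.

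\subsection{Exponential sums}

Let $H\ge1$. By Dirichlet's theorem, every $\omega\in\R/\Z$ can be written as
\begin{equation}\label{dir}
\omega=\frac bq+\frac{\xi}{H^2},\qquad(b,q)=1,\qquad Kq\le2H,\quad\text{where }K=1+|\xi| .
\end{equation}
The next lemma is a form of the double large sieve of Bombieri and Iwaniec \cite{BI}.

\begin{lemma}\label{lem:sieve}
Let $1\le k\le n$, let $\omega$ be as in \eqref{dir}, and let $\lambda$ be a probability measure on $\Z^k\cap[-H,H]^k$. Suppose that the intersection of any cube of side $H/K$ with any class modulo $q$ has mass at most $\delta$. Then, for $|f|,|g|\le1$,
\[
\Big|\iint f(z)g(z')\,e(\omega|z-z'|^2)\,d\lambda(z)d\lambda(z')\Big|\ll\delta\,(Kq)^{k/2}.
\]
\end{lemma}

\begin{proof}
Absorb $e(\omega|z|^2)$ and $e(\omega|z'|^2)$ into $f$ and $g$. The integral becomes $B=\int f(z)F(z/H,z)\,d\lambda(z)$, where
\[
F(u,c)=\int g(z')\,e\Big(-\frac{2\xi\,u\cdot z'}{H}-\frac{2b\,c\cdot z'}{q}\Big)d\lambda(z'),\qquad u\in\R^k,\ c\in(\Z/q\Z)^k.
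\]
Cover $[-1,1]^k$ by nonoverlapping cubes $I\subset[-2,2]^k$ of side $1/K$. Cauchy--Schwarz, followed by the one-dimensional Sobolev inequality in each coordinate, gives
\[
|B|^2\le\delta\sum_{I,c}\sup_{u\in I}|F(u,c)|^2
\ll\delta K^k\sum_{\iota\in\{0,1\}^k}\sum_c\int_{\R^k}\big|K^{-|\iota|}\partial_u^\iota F(u,c)\big|^2e^{-\pi|u|^2}du .
\]
Each $K^{-|\iota|}\partial_u^\iota F$ has the same form as $F$, with $g$ replaced by a function that is $O(1)$. Expanding the square, summing over $c$ and integrating over $u$, we get
\[
|B|^2\ll\delta(Kq)^k\iint\mathbf 1[2z\equiv2z'\ (q)]\,e^{-4\pi\xi^2|z-z'|^2/H^2}\,d\lambda(z)d\lambda(z').
\]
Since $|z-z'|\ll H$, the exponential is $O(e^{-K^2|z-z'|^2/H^2})$. For fixed $z$, the congruence allows at most $2^k$ classes for $z'$. Summing over cubes of side $H/K$ shows that the last double integral is $O(\delta)$.
\end{proof}

\begin{lemma}\label{lem:count}
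For $H\ge1$, a nonzero integer $U$ and $c\in\Z^n$, the equation $U|v|^2+c\cdot v=0$ has $O(H^{n-2})$ solutions $v\in\Z^n\cap[-H,H]^n$.
\end{lemma}

\begin{proof}
Let $z,z'$ be independent and uniform in $\Z^n\cap[-H,H]^n$, and put
\[
W(\omega)=\sup_{y\in\R}\big|\E\,e\big(\omega(z_1-z_1')^2+y(z_1-z_1')\big)\big| .
\]
Lemma \ref{lem:sieve}, with $k=1$ and $\delta=3/(Kq)$, gives $W(\omega)\ll(Kq)^{-1/2}$. By orthogonality, the probability that $z-z'$ solves the equation is at most
\[
\int_0^1W(U\omega)^nd\omega=\int_0^1W(\omega)^nd\omega\ll H^{-2}\sum_{q\ge1}q\int_\R\big(q(1+|\xi|)\big)^{-n/2}d\xi\ll H^{-2}.
\]
Each $v\in\Z^n\cap[-H,H]^n$ equals $z-z'$ with probability $\gg H^{-n}$.
\end{proof}

Fix $Q$ and $a\in X_Q$, represented in $[0,Q)^n$. Put $H=H_j=1+\sqrt{N_j}/Q$. Let $\lambda_j$ be the uniform probability measure on $\{z:a+Qz\in V_j\}\subset\Z^n\cap[-H,H]^n$, and set
\[
\Phi_j(\omega)=\iint\mathbf 1_{A_j}(a+Qz)\,\mathbf 1_{A_j}(a+Qz')\,e(\omega|z-z'|^2)\,d\lambda_j(z)d\lambda_j(z').
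\]

\begin{lemma}\label{lem:minor}
For $j\ge j_0(Q)$ and $\omega$ as in \eqref{dir}, we have $|\Phi_j(\omega)|\ll(Kq)^{-5/2}$. The implied constant does not depend on $Q$ or $a$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:sieve}, and since $n\ge11$, it suffices to show that the intersection of a cube of side $H/K$ with a class modulo $q$ has $\lambda_j$-mass $O((Kq)^{3-n})$.

If $x_0\in V_j$ corresponds to one point of this intersection, then the others correspond to points $x_0+Qqv$ with
\[
|v|_\infty\le 2H/(Kq),\qquad Qq|v|^2+2x_0\cdot v=0 .
\]
By Lemma \ref{lem:count} and (F1), the mass is at most $C_Q(Kq)^{2-n}$ for some constant $C_Q$. This suffices when $Kq\ge C_Q$.

Suppose that $Kq<C_Q$. In the variable $x/\sqrt{N_j}$, the cube is covered by $O(1)$ cubes of a fixed grid of side $1/\lfloor K\rfloor$. Each of them meets the sphere in a set of $\sigma$-measure $O(K^{1-n})$. For the given $Q$, only finitely many grid cubes and residue classes occur. So (F1) for the modulus $Qq$, together with (F2), bounds all these masses by $O(K^{1-n}q^{2-n})$ once $j$ is large.
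\end{proof}

\subsection{Constructing a measurable avoiding set}

Pass to a subsequence along which $|A_j|/|V_j|$ tends to its upper limit $\delta$. By (F1) and a diagonal argument, we may assume that for all $Q$ divisible by $4$ and all $a\in X_Q$,
\[
\frac1{|V_{j,Q,a}|}\sum_{x\in A_j\cap V_{j,Q,a}}F\Big(\frac x{\sqrt{N_j}}\Big)\to\int Ff_{Q,a}\,d\sigma\qquad(F\text{ continuous}),
\]
where $0\le f_{Q,a}\le1$. Then $\E_a\int f_{Q,a}\,d\sigma=\delta$. Also, $f_{Q,a}$ is the average of $f_{QL,a'}$ over the classes $a'\in X_{QL}$ inside $a$. So the energy $E(Q)=\E_a\|f_{Q,a}\|_2^2\in[0,1]$ satisfies
\[
E(QL)-E(Q)=\E_a\E_{a'\subset a}\|f_{QL,a'}-f_{Q,a}\|_2^2 .
\]

Fix an integer $M\ge2$, and put $L=M!$ and $\varepsilon=M^{-4}$. Some $Q\in\{4L,4L^2,\dots\}$ has $E(QL)-E(Q)\le\varepsilon^3$. By Markov's inequality there is a class $a\in X_Q$ such that $h=f_{Q,a}$ satisfies
\begin{equation}\label{reg}
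\int h\,d\sigma\ge\delta-\varepsilon,\qquad\E_{a'\subset a}\|f_{QL,a'}-h\|_2^2\le\varepsilon^2 .
\end{equation}
We show that $R_h(t)\ll M^{-1/2}$.

Use this $Q$ and $a$ to define $H$ and $\Phi_j$. For large $j$, the number $D_j/Q^2$ is an integer divisible by $L$. Since $A_j$ has no pair at squared distance $D_j$,
\begin{equation}\label{zero}
H^2\int_0^1\Phi_j(\omega)\,e(-\omega D_j/Q^2)\,d\omega=0 .
\end{equation}
The \emph{major arcs} consist of the points $b/q+\xi/H^2$ with $(b,q)=1$, $q\le M$ and $|\xi|\le M$. They are disjoint for large $j$. By Lemma \ref{lem:minor}, the rest of the circle contributes to \eqref{zero} at most a constant times
\[
\sum_{q\ge1}q\int_{\max(q,|\xi|)>M}\big(q(1+|\xi|)\big)^{-5/2}d\xi\ll M^{-1/2}.
\]

On a major arc, $e(-\omega D_j/Q^2)\to e(-\xi\Delta)$, where $\Delta=2-2t$. Splitting into classes modulo $QL$, we see that $\Phi_j(b/q+\xi/H^2)$ tends to
\[
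\E_{a',a''\subset a}\ e\Big(\frac bq\Big|\frac{a'-a''}{Q}\Big|^2\Big)\iint f_{QL,a'}(x)f_{QL,a''}(y)\,e(\xi|x-y|^2)\,d\sigma(x)d\sigma(y).
\]
By \eqref{reg} and (F3), this equals $S(b/q)\Psi(\xi)+O(\varepsilon)$, where
\[
S(b/q)=\E_{v\in a^\perp}e(b|v|^2/q),\qquad\Psi(\xi)=\iint h(x)h(y)\,e(\xi|x-y|^2)\,d\sigma(x)d\sigma(y).
\]
Letting $j\to\infty$ in \eqref{zero} therefore gives
\begin{equation}\label{main}
\Big(\sum_{q\le M}\ \sum_{\substack{b\bmod q\\(b,q)=1}}S(b/q)\Big)\int_{-M}^M\Psi(\xi)e(-\xi\Delta)\,d\xi=O(M^{-1/2}+M^3\varepsilon)=O(M^{-1/2}).
\end{equation}

The first factor is real, and we bound it from below. Since $|a|^2\equiv1\pmod L$, the group $(\Z/L\Z)^n$ is the orthogonal direct sum of the span of $a$ and $a^\perp\cong(\Z/L\Z)^{n-1}$. Squaring the Gauss sum in the usual way gives
\[
|S(b/q)|^2\le\mathbb P_{v\in a^\perp}\big(2v\equiv0\ (q)\big)=\big((2,q)/q\big)^{n-1}.
\]
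Also $S(0)=1$, and $S(1/2)\in\{0,1\}$ because $|v|^2$ is linear modulo $2$. So the first factor in \eqref{main} is at least
\[
1-\sum_{q\ge3}q\big((2,q)/q\big)^5\ge1-3\sum_{k\ge2}k^{-4}>\tfrac12 .
\]

Since $\Psi(\xi)=\lim_j\Phi_j(\xi/H^2)$, Lemma \ref{lem:minor} gives $|\Psi(\xi)|\ll(1+|\xi|)^{-5/2}$. Hence \eqref{main} implies $\int_\R\Psi(\xi)e(-\xi\Delta)\,d\xi=O(M^{-1/2})$. By Fourier inversion this integral equals $\frac12c_n(1-t^2)^{(n-3)/2}R_h(t)$. So $R_h(t)\ll M^{-1/2}$, as claimed.

We finish with compactness and density points, as in DeCorte and Pikhurko \cite{DP}. Let $M\to\infty$, and let $h_*$ be a weak subsequential limit in $L^2(\sigma)$ of the functions $h$. Then $0\le h_*\le1$ and $\int h_*\,d\sigma\ge\delta$. The spaces of spherical harmonics are finite-dimensional and $G_\ell(t)\to0$. By \eqref{FH}, the map $h\mapsto R_h(t)$ is therefore weakly continuous on bounded sets. Thus $R_{h_*}(t)=0$.

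Let $A$ be the set of Lebesgue density points of $\{h_*>0\}$, so that $\sigma(A)\ge\delta$. Suppose that $x,y\in A$ and $x\cdot y=t$. Choose $O$ uniformly from the ball of radius $\eta$ about the identity of $SO(n)$. The point $Ox$ lies within a constant times $\eta$ of $x$, and its law has density $\ll\eta^{1-n}$ with respect to $\sigma$. The same holds for $Oy$ and $y$. So $h_*(Ox)h_*(Oy)>0$ with probability tending to $1$ as $\eta\to0$. By \eqref{FH}, this contradicts $R_{h_*}(t)=0$.

Hence $A$ is $\theta$-avoiding and $\delta\le m_n(\theta)$. Theorem \ref{thm:transfer} is proved.\qed

\section{Proofs of Theorems \ref{thm:sphere}--\ref{thm:uniform}}

Let $r>1/2$ and $\sin\alpha=1/(2r)$. In Theorem \ref{thm:transfer} take $D_j=(j!)^2$, and let $N_j$ be the largest integer that is at most $r^2(j!)^2$ and congruent to $1$ modulo $j!$. The set $V_j/j!\subset\mathbb Q^n$ lies on a sphere of radius at most $r$, so it embeds isometrically in $S_r^n$. The independence ratio of its unit distance graph is at most $m_n(\theta)+o(1)$ as $j\to\infty$. Therefore
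\begin{equation}\label{chi}
\chi(S_r^n)\ge\frac1{m_n(\theta)},\qquad\chi(\mathbb Q^n)\ge\frac1{m_n(\theta)}\qquad(n\ge11).
\end{equation}
Averaging over translates of $V_j/j!$ also shows that a measurable subset of $\R^n$ avoiding distance $1$ has upper density at most $m_n(\theta)$.

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
Averaging over great subspheres gives $m_n(\theta)\le m_{n-1}(\theta)$, so it suffices to bound $m_n(\theta)$ for odd $n$. Use $\sigma(A_\rho)\le1$ in Theorem \ref{thm:expand}. Then let $a\downarrow\alpha$ and $\rho\uparrow\rho_*=\min(\beta,\pi/2-\alpha)$. We obtain
\[
\limsup_{n\to\infty}m_n(\theta)^{1/n}\le\frac{\sin\alpha}{\sin(\alpha+\rho_*)} .
\]
The condition $\beta\ge\pi/2-\alpha$ means $t_+\le\sin^2\alpha=(1-t)/2$. This is equivalent to $t\le1/3$, and so to $r\le\sqrt3/2$. In that case the right side is $\sin\alpha=1/(2r)$. Otherwise $\rho_*=\beta$ and $\sin\beta=\sqrt{1-t}=\sqrt2\sin\alpha$, so
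\[
\frac{\sin(\alpha+\beta)}{\sin\alpha}=\cos\beta+\sqrt2\cos\alpha=\sqrt t+\sqrt{1+t}.
\]
In both cases
\begin{equation}\label{mn}
m_n(\theta)\le(b(r)-o(1))^{-n}.
\end{equation}
Now apply \eqref{chi} with $n-1$ in place of $n$.
\end{proof}

An open cap of radius $\theta/2$ is $\theta$-avoiding. So \eqref{mn} also shows that $m_n(\theta)=(\sin(\theta/2)+o(1))^n$ for $\arccos(1/3)\le\theta<\pi$. For the case $\theta=\pi/2$, which is Witsenhausen's problem, see the recent preprint \cite{Cap}.

\begin{proof}[Proof of Theorem \ref{thm:space}]
Combine \eqref{mn} with \eqref{chi} and the sentence following it. Then use $b(r)\to1+\sqrt2$ as $r\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Here $t\le0$. Let $k\ge11$ be odd, and let $A\subset S^{k-1}$ be compact and $\theta$-avoiding, with $\sigma(A)>0$. Among any $k+2$ points of $A$, two have a nonnegative inner product. This inner product is not $t$, so it exceeds $t$.

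Take $N$ independent uniform points of $A$, and join two of them if their inner product exceeds $t$. This graph has independence number at most $k+1$. By Tur\'an's theorem it has at least $\frac12(N^2/(k+1)-N)$ edges. Taking expectations and letting $N\to\infty$ gives $\Gamma_A((t,1])\ge\sigma(A)/(k+1)$. By Lemma \ref{lem:pairs},
\[
m_k(\theta)\le4\sqrt k\,(k+1)(2r)^{1-k}.
\]
Choose $k$ to be the odd member of $\{n-2,n-1\}$. Since $S_r^k\subset S_r^{n-1}$ and $2r\le\sqrt2$, \eqref{chi} gives the lower bound. The upper bound is \eqref{rogers}.

The statements about $r_n$ follow from these bounds when $r_n\le1/\sqrt2$. When $r_n>1/\sqrt2$, the sphere contains a copy of $S_{1/\sqrt2}^{n-2}$, whose chromatic number is exponential in $n$.
\end{proof}

\end{document}
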